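\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\CH{\mathbb{CH}}
\newcommand\M{\mathbf M}
\newcommand\V{\mathbf V}
\newcommand\Lie{\mathcal L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Isoperimetry of cycles in complex hyperbolic space]{The isoperimetric inequality for cycles in complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F. Almgren has shown that round spheres solve the euclidean isoperimetric problem in every dimension and codimension. We prove a hermitian counterpart of his theorem in complex hyperbolic space $\CH^n$. Among all integral $(2k-1)$-cycles that enclose a given integral of the $k$th power of the K\"ahler form, exactly the geodesic spheres of the totally geodesic subspaces $\CH^k$ have least mass. As a consequence, every $k$-dimensional complex subvariety of $\CH^n$ satisfies the sharp isoperimetric inequality of $\CH^k$, whatever its codimension.
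\end{abstract}

\maketitle

\section{Introduction}

In \cite{Almgren}, Almgren showed that every integral cycle in euclidean space bounds a current no larger than the flat ball whose boundary has the same mass. Since complex varieties minimize mass, the $k$-dimensional subvarieties of $\C^n$ therefore satisfy the isoperimetric inequality of $\C^k$.

Hermitian integral geometry suggests how to pose the corresponding problem in a curved space. Fu \cite{Fu} determined the algebra of unitarily invariant valuations on $\C^n$ in terms of two generators $t$ and $s$, and Bernig, Fu and Solanes \cite{BFS} carried this description over to all complex space forms. The value of $t^{2k-1}$ on a closed submanifold $S$ of dimension $2k-1$ is a multiple of its volume. The valuation $s^k$ counts the complex planes of codimension $k$ that meet a filling $T$ of $S$. If the intersections are counted with signs, the result is a multiple of $\int_T\omega^k$, where $\omega$ is the K\"ahler form, and it depends only on $S$. We ask for the sharp inequality between these two measurements of $S$.

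In complex hyperbolic space even the case $k=n$ remained open for a long time, under the name of the Gromov--Ros conjecture. Silini \cite{Silini} treated sets with circular symmetry, and Kalaj \cite{Kalaj} has recently proved the conjecture in all rank one symmetric spaces of noncompact type. Our main result (Thm. \ref{thm:main} below) settles the problem in $\CH^n$ for every $k$. We take the holomorphic sectional curvature to be $-4$, write $\M$ for mass, and put $c_k:=\pi^k/k!$.

\begin{maintheorem}
Let $1\le k\le n$, let $T$ be a compactly supported integral current of dimension $2k$ in $\CH^n$, and put $v:=|T(\omega^k/k!)|$. Then
\begin{equation}\label{eq:intro}
\M(\partial T)^2\ \ge\ 4k^2\left(c_k^{1/k}\,v^{2-1/k}+v^2\right).
\end{equation}
If $\partial T\ne0$, equality holds exactly when $\partial T$ is a geodesic sphere of multiplicity one in a totally geodesic $\CH^k$.
\end{maintheorem}

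When $T$ is a domain in a complex subvariety, $v$ is its volume, and (\ref{eq:intro}) is the isoperimetric inequality of $\CH^k$. The sharp $L^1$ Sobolev and Faber--Krahn inequalities on complex submanifolds follow.

The new cases are $1<k<n$. For $k=n$ we obtain another proof of the complex case of Kalaj's theorem, and for holomorphic disks the case $k=1$ is contained in Bol's classical inequality. In the intermediate dimensions each term on the right of (\ref{eq:intro}) was available separately. The first comes from the sharp filling inequality in CAT(0) spaces (\cite{OpenAI}, cf. also \cite{Lytchak}), and the second from Stokes' theorem. Comparison with real hyperbolic space cannot give their sum, because the boundary of a large ball of volume $v$ has mass about $(2k-1)v$ there, against $2kv$ here.

The proof shows that a cycle of least mass has circular symmetry. We choose a center for the ball model of $\CH^n$ and sum the second variation over the euclidean translations of the model. After a radial first variation is subtracted, the integrand has a sign on every plane of dimension $2k-1$ (Prop. \ref{prop:laplacian}). No regularity of the minimizer is needed, which matters in higher codimension.

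Several ingredients have precedents. Balanced test variations go back to Barbosa and do Carmo \cite{BdC}, and averaging the second variation of a current over holomorphic vector fields goes back to Lawson and Simons \cite{LS}. The scheme of choosing a center, taking a trace, and subtracting a radial variation to obtain a pointwise sign appears in \cite{Kalaj}, where it is applied to hypersurfaces and to a different family of deformations. The comparison of circular objects with a space of constant curvature is in the spirit of \cite{Silini}.

\section{General results}

Throughout we fix $1\le k\le n$ and put $m:=2k-1$. A \emph{cycle} is a compactly supported integral current $S$ of dimension $m$ with $\partial S=0$. Its mass measure is denoted by $\|S\|$. Our reference for currents is \cite{Federer}.

\subsection{The ball model}

Let $\langle\,,\rangle$ be the hermitian product of $\C^n$, linear in its first argument. Let $|\cdot|$ be the euclidean norm and $J$ multiplication by $i$. We identify $\CH^n$ with the open unit ball. If $r$ is the hyperbolic distance from the origin then $|z|=\tanh r$. Put
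$$
u:=\frac1{1-|z|^2}=\cosh^2r,\qquad \sigma:=u-1=u|z|^2,\qquad \gamma(X):=u\langle X,z\rangle .
$$
Thus $\gamma=\partial\log u$. The metric is $g=\re h$, where
\begin{equation}\label{eq:metric}
h(X,X'):=u\langle X,X'\rangle+\gamma(X)\overline{\gamma(X')}
\end{equation}
is the complex Hessian of $\log u$.

We also write $z$ for the position vector field, and $\nu$ for the $g$-unit radial field on $z\ne0$. Then
\begin{equation}\label{eq:radial}
z=u|z|\,\nu,\qquad \gamma=|z|\,h(\,\cdot\,,\nu),\qquad \nabla u=2z .
\end{equation}
The metric $g$ is $u^2$ times the euclidean metric on $\C z$, and $u$ times the euclidean metric on the orthogonal complement of $\C z$.

Denote by $\partial_b$ the derivative in the constant direction $b\in\C^n$, and by $\Delta$ the euclidean Laplacian. Both act on the coefficients of a tensor in the standard coordinates.

\begin{lemma}\label{lm:derivatives}
For $z\ne0$ we have $\partial_bg=2|z|A_b$, where
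\begin{equation}\label{eq:A}
A_b(X,X):=g(b,\nu)g(X,X)+g(X,\nu)g(X,b)+g(X,J\nu)g(X,Jb).
\end{equation}
Furthermore
\begin{equation}\label{eq:Delta g}
\Delta g=4\big((n-1)u+2u^2\big)g+4\big((n-1)u+4u^2\big)|\gamma|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_bu=2u\re\gamma(b)$ and $\partial_b\gamma(X)=\gamma(b)\gamma(X)+h(X,b)$. Hence
$$
\partial_bg(X,X)=2\re\gamma(b)\,g(X,X)+2\re\big(h(X,b)\overline{\gamma(X)}\big).
$$
By (\ref{eq:radial}) this is the first assertion. For the second, note that $\Delta$ commutes with taking the complex Hessian, that
$$
\Delta\log u=4\big((n-1)u+u^2\big),
$$
and that the complex Hessian of $u^j$ is $u^j(jh+j^2\gamma\otimes\bar\gamma)$.
\end{proof}

Let $E$ be a real $m$-plane at a point $z\ne0$, and $P$ the $g$-orthogonal projection onto $E$. Put $\xi:=P\nu$ and $\eta:=PJ\nu$, and define
\begin{equation}\label{eq:angles}
p:=g(\xi,\xi),\qquad q:=1-g(\eta,\eta),\qquad a:=g(\xi,\eta),\qquad w:=g(J\xi,\eta).
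\end{equation}
We abbreviate
$$
\ell:=g(\xi,\xi)+g(\eta,\eta)=1+p-q .
$$
The numbers $p,q$ are nonnegative. They both vanish exactly when $E$ is tangent to the sphere about the origin and contains the direction $J\nu$ of the Hopf circle.

For a vector field $X$ put $\dv_EX:=\frac12\tr_E\Lie_Xg$, the trace being taken with respect to $g$.

\begin{lemma}\label{lm:div}
For any smooth function $\psi$,
$$
\dv_E\big(\psi(u)z\big)=\psi(u)(mu+\sigma\ell)+2\psi'(u)\,u\sigma p .
$$
\end{lemma}

\begin{proof}
Lemma \ref{lm:derivatives}, applied at the given point with $b=z=u|z|\nu$, gives $\Lie_zg=2g+2\sigma A_\nu$. Since $\tr_EA_\nu=m+\ell$, we obtain $\dv_Ez=mu+\sigma\ell$. The remaining term is
$$
\psi'g(\nabla u,Pz)=2\psi'u^2|z|^2p=2\psi'u\sigma p. \qedhere
$$
\end{proof}

\subsection{Symplectic volume}

Let $\omega_0$ be the euclidean K\"ahler form and $\alpha_0:=\frac12\iota_z\omega_0$. The K\"ahler form of $g$ is $\omega=d(u\alpha_0)$. Put
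$$
\lambda_0:=\frac1{k!}\,\alpha_0\wedge\omega_0^{k-1}=\frac1{2k}\,\iota_z\frac{\omega_0^k}{k!},
\qquad
\lambda:=\frac1{k!}\,u\alpha_0\wedge\omega^{k-1}=u^k\lambda_0 .
$$
Then $d\lambda=\omega^k/k!$. The \emph{symplectic volume} enclosed by a cycle $S$ is
$$
\V(S):=S(\lambda).
$$
Every cycle bounds a compactly supported integral current $T$, for example a cone, and $\V(S)=T(\omega^k/k!)$ for any such $T$. Thus $\V$ is additive and invariant under holomorphic isometries. Wirtinger's inequality (\cite{Federer}, 1.8.2) gives
\begin{equation}\label{eq:wirtinger}
|\V(\partial T)|\le\M(T).
\end{equation}

\begin{lemma}\label{lm:volume}
Define the radial vector fields
$$
Z:=u^{-1}z,\qquad Y:=\big((m+3)u+2n-m-1\big)z .
$$
Then $\Lie_Z\lambda=2k\lambda$ and $\Delta\lambda=\Lie_Y\lambda$.
\end{lemma}

\begin{proof}
We have $\iota_z\lambda=0$, $\Lie_z\lambda_0=2k\lambda_0$ and $\Lie_zu=2u\sigma$. Hence
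$$
\Lie_{\psi z}\lambda=2k\,\psi\,u\,\lambda
$$
for every function $\psi$, which gives the first relation.

The coefficients of $\lambda_0$ are linear functions, so
$$
\Delta\big(f(|z|^2)\lambda_0\big)=4\big(|z|^2f''+(n+1)f'\big)\lambda_0 .
$$
For $f=u^k$ we have $f'=ku^{k+1}$ and $f''=k(k+1)u^{k+2}$. Therefore
$$
\Delta\lambda=4k\big((k+1)u+n-k\big)u\,\lambda=\Lie_Y\lambda . \qedhere
$$
\end{proof}

If $X$ is a smooth vector field near $\spt S$, the first variations of $\M$ and $\V$ along $X$ are
$$
\delta\M(X)=\int\dv_EX\,d\|S\|,\qquad \delta\V(X)=S(\Lie_X\lambda),
$$
where $E$ is the approximate tangent plane of $S$.

\subsection{The classical case: $\C^n$}

Let $\M_0$ denote euclidean mass. We use the following theorem of Almgren \cite{Almgren}.

\begin{theorem}\label{thm:almgren}
Let $S'\ne0$ be a compactly supported integral $(2k-1)$-cycle in $\R^{2n}$. Let $v'$ be the least mass of an integral current with boundary $S'$. Then
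$$
\M_0(S')\ge2k\,c_k^{1/2k}\,(v')^{1-1/2k},
$$
with equality only if $S'$ is a round sphere of multiplicity one.
\end{theorem}

Put $v:=|S'(\lambda_0)|$. By Wirtinger's inequality $v\le v'$, and the comass of $\lambda_0$ at a point $\zeta$ is at most $|\zeta|/2k$. Thus every cycle $S'$ in $\C^n$ satisfies
\begin{equation}\label{eq:two bounds}
\M_0(S')\ge2k\,c_k^{1/2k}\,v^{1-1/2k},\qquad \int|\zeta|\,d\|S'\|(\zeta)\ge2kv .
\end{equation}

\subsection{Circular cycles}

Put
$$
I(v):=2k\sqrt{c_k^{1/k}\,v^{2-1/k}+v^2}.
$$
This function is increasing, and $I(v)/v$ is decreasing. A geodesic ball of radius $R$ in $\CH^k$ has volume $v=c_k\sinh^{2k}R$, and its boundary has volume
$$
2kc_k\sinh^{2k-1}R\,\cosh R=I(v).
$$
By a \emph{standard sphere} we mean the boundary of such a ball in a totally geodesic $\CH^k\subset\CH^n$, with either orientation and with multiplicity one.

\begin{definition}
A cycle $S$ is \emph{circular} if its tangent planes satisfy $p=q=0$ at $\|S\|$-almost every point.
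\end{definition}

\begin{proposition}\label{prop:circular}
If $S\ne0$ is circular then $\M(S)\ge I(|\V(S)|)$, with equality only if $S$ is a standard sphere.
\end{proposition}

\begin{proof}
The map $\zeta:=\sqrt u\,z$ is the standard symplectomorphism of $\CH^n$ onto $\C^n$ (cf. \cite{McDuff}). It pulls $\alpha_0$ back to $u\alpha_0$, and hence $\lambda_0$ back to $\lambda$. Put $S':=\zeta_\#S$ and $v:=|\V(S)|=|S'(\lambda_0)|$.

The differential of $\zeta$ is isometric on $(\C z)^\perp$. It carries the unit vector $J\nu$ to a vector of length $u^{-1/2}$ perpendicular to that subspace. Since $S$ is circular and $u=1+|\zeta|^2$, it follows that
$$
\M(S)=\int\sqrt{1+|\zeta|^2}\,d\|S'\|
\ \ge\ \left[\M_0(S')^2+\Big(\int|\zeta|\,d\|S'\|\Big)^2\right]^{1/2}
\ \ge\ I(v).
$$
The first inequality is the triangle inequality for the $\R^2$-valued function $(1,|\zeta|)$, and the second is (\ref{eq:two bounds}).

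Suppose that equality holds. Then $|\zeta|$ has a constant value $\rho$ on $\spt S'$, and both relations in (\ref{eq:two bounds}) are equalities. By the first and Thm. \ref{thm:almgren}, $S'$ is a round sphere of multiplicity one which bounds a flat ball of volume $v$. The equality case of Wirtinger's inequality shows that this ball lies in a complex affine $k$-plane. The second equality reads $\rho\,\M_0(S')=2kv$, so the ball has radius $\rho$. Its boundary lies in $\{|\zeta|=\rho\}$, so it is centered at the origin. Hence $S$ is a standard sphere.
\end{proof}

\section{The case of an arbitrary cycle}

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
Every cycle $S$ in $\CH^n$ satisfies
\begin{equation}\label{eq:main}
\M(S)\ge I(|\V(S)|).
\end{equation}
Equality holds if and only if $S$ is zero or a standard sphere.
\end{theorem}

Call a cycle $S$ \emph{isoperimetric} if $\V(S)\ne0$ and no cycle with the same symplectic volume has smaller mass. We will reduce the theorem to such cycles and then prove that they are circular.

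\subsection{Existence of minimizers}

Fix $v_0>0$ and put
$$
\Psi(v):=I(v_0)\min\{|v|/v_0,\,1\},\qquad \mathcal F(S):=\M(S)-\Psi(\V(S)).
$$
The function $\Psi$ has Lipschitz constant $L:=I(v_0)/v_0$. The monotonicity properties of $I$ give
\begin{equation}\label{eq:Psi}
\Psi(v)\le I(|v|),\quad\text{with equality if }|v|=v_0 .
\end{equation}
The following argument is of a familiar type for homogeneous spaces (cf. \cite{Morgan}).

\begin{lemma}\label{lm:existence}
The functional $\mathcal F$ attains its minimum on the set of all cycles.
\end{lemma}

\begin{proof}
Let $B(x,\rho)$ denote a closed geodesic ball, and put $B_R:=B(0,R)$. The function $\Psi$ is bounded, $\M$ is weakly lower semicontinuous, and $\V$ is weakly continuous on cycles supported in $B_R$. By the compactness theorem (\cite{Federer}, 4.2.17), $\mathcal F$ has a minimizer $S_R$ among these cycles. Comparison with the zero cycle gives $\M(S_R)\le I(v_0)$.

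We claim that there is $\delta>0$, independent of $R$, such that
\begin{equation}\label{eq:density}
\|S_R\|(B(x,1))\ge\delta\qquad\text{for all }x\in\spt S_R .
\end{equation}
Put $D:=B(x,1)\cap B_R$. There is a constant $C=C(n)$ such that, for $1\le j\le m$, every integral $j$-cycle of mass $\mu$ supported in $D$ bounds an integral current in $D$ of mass at most $C\mu^{(j+1)/j}$. To see this, apply the isoperimetric inequality of Federer and Fleming (\cite{Federer}, 4.2.10) in the unit ball of normal coordinates at $x$. Then apply the nearest point retraction onto the convex set $D$, which does not increase distances.

Put $\mu(\rho):=\|S_R\|(B(x,\rho))>0$, and let $S^\rho$ be the restriction of $S_R$ to $B(x,\rho)$. For almost every $\rho\in(0,1)$ the current $\partial S^\rho$ is integral, with mass at most $\mu'(\rho)$. For such $\rho$ there are two possibilities.

Suppose first that $\partial S^\rho=\partial U$ for some integral current $U$ in $D$ with $\M(U)\le\mu(\rho)/2$. The cycle $S^\rho-U$ has mass at most $2\mu(\rho)$. By (\ref{eq:wirtinger}) its symplectic volume is at most $C(2\mu(\rho))^{(m+1)/m}$ in absolute value. Comparing $S_R$ with $S_R-S^\rho+U$ we find
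$$
\tfrac12\mu(\rho)\le LC\big(2\mu(\rho)\big)^{(m+1)/m}.
$$
This bounds $\mu(\rho)$, and hence $\mu(1)$, from below by a positive constant.

Suppose next that there is no such $U$. Then
$$
\mu'(\rho)\ge\big(\mu(\rho)/2C\big)^{(m-1)/m}.
$$
For $m\ge3$ this follows from the choice of $C$. For $m=1$ it holds because $\partial S^\rho$ is then a nonzero integral $0$-current. If this second possibility occurs for almost every $\rho$, integration again bounds $\mu(1)$ from below. This proves (\ref{eq:density}).

Fix an integer $N\ge I(v_0)/\delta$. By (\ref{eq:density}), a subset of $\spt S_R$ whose points have mutual distances greater than $2$ has at most $N$ elements. Thus $\spt S_R$ is covered by at most $N$ closed balls of radius $2$. The connected components of their union are disjoint compact sets of diameter at most $4N$, and the restriction of $S_R$ to each component is a cycle.

Move each of these cycles into $B_{4N}$ by a holomorphic isometry, and add the results. This preserves $\V$ and does not increase $\M$. Hence $\mathcal F(S_{4N})\le\mathcal F(S_R)$ for every $R$, so $S_{4N}$ is the required minimizer.
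\end{proof}

\subsection{Choosing the center}

\begin{lemma}\label{lm:multiplier}
Let $S$ be isoperimetric. There is a constant $H\ne0$ with the following properties.
\begin{itemize}
\item $\delta\M(X)=H\,\delta\V(X)$ for every smooth vector field $X$ near $\spt S$.
\item If $\delta\M(X)=0$ and $\phi_\varepsilon$ is the flow of $X$, then
$$
\frac{d^2}{d\varepsilon^2}\Big|_{\varepsilon=0}(\M-H\V)(\phi_{\varepsilon\#}S)\ge0 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:volume}, the flow $\chi_\theta$ of $Z$ multiplies $\V$ by $e^{2k\theta}$. In particular $\delta\V(Z)\ne0$. Put $H:=\delta\M(Z)/\delta\V(Z)$ and
$$
f(\varepsilon,\theta):=(\M-H\V)(\chi_{\theta\#}\phi_{\varepsilon\#}S).
$$
The area formula shows that $f$ is smooth near $(0,0)$, and $f_\theta(0,0)=0$ by the choice of $H$.

Define $\theta(\varepsilon)$ by $e^{2k\theta(\varepsilon)}\V(\phi_{\varepsilon\#}S)=\V(S)$. Since $S$ is isoperimetric, $f(\varepsilon,\theta(\varepsilon))$ has a minimum at $\varepsilon=0$. Its first derivative there is $f_\varepsilon(0,0)$, which proves the first assertion. Lemma \ref{lm:div} gives $\delta\M(z)>0$, so $H\ne0$.

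If $\delta\M(X)=0$ it follows that $\delta\V(X)=0$, i.e. $\theta'(0)=0$. The second derivative at the minimum is then $f_{\varepsilon\varepsilon}(0,0)$, which proves the second assertion.
\end{proof}

\begin{lemma}\label{lm:center}
Any cycle $S\ne0$ may be moved by a holomorphic isometry so that $\delta\M(b)=0$ for every constant vector field $b\in\C^n$.
\end{lemma}

\begin{proof}
For $o\in\CH^n$ put
$$
u_o(z):=\cosh^2d(o,z)=\frac{|1-\langle z,o\rangle|^2}{(1-|z|^2)(1-|o|^2)},
\qquad
\Theta(o):=\tfrac12\,\delta\M(\nabla u_o).
$$
By (\ref{eq:radial}), Lemma \ref{lm:div} and homogeneity, $\Theta(o)\ge m\int u_o\,d\|S\|$. Thus the smooth function $\Theta$ tends to $+\infty$ at infinity and has a minimum. We move a minimum point to the origin.

The derivative of $u_o$ at $o=0$ in the direction $b$ is $-2u\re\langle z,b\rangle$, and (\ref{eq:metric}) gives
$$
\nabla\big(u\re\langle z,b\rangle\big)=b+\langle z,b\rangle z .
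$$
Hence $\delta\M(b+\langle z,b\rangle z)=0$. The field $b-\langle z,b\rangle z$ is an infinitesimal automorphism of the ball, so $\delta\M$ vanishes on it as well. Adding the two relations gives the result.
\end{proof}

\subsection{The Laplacian of the mass integrand}

Fix a real $m$-plane $E\subset\C^n$ and a nonzero $m$-vector spanning it. Let $F(z)$ be the norm of this constant $m$-vector in the metric $g$ at $z$. The ratio $\Delta F/F$ depends only on $z$ and $E$. The next proposition compares it with the divergence of the field $Y$ of Lemma \ref{lm:volume}.

\begin{proposition}\label{prop:laplacian}
For $z\ne0$, in the notation (\ref{eq:angles}),
\begin{equation}\label{eq:identity}
\frac{\Delta F}F-\dv_EY=-\sigma G,
\end{equation}
where
$$
G:=\big((m+3)u+3\big)p+\big((m-1)u+1\big)q-4w+\sigma\big((p+q)^2+4a^2\big).
$$
Furthermore $G\ge p+q$.
\end{proposition}

\begin{proof}
In this proof all bilinear forms are restricted to $E$. Their traces and norms are taken with respect to $g$. Since $F$ is the square root of a Gram determinant,
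$$
\frac{\partial_b^2F}F=\frac12\tr\partial_b^2g+\frac14(\tr\partial_bg)^2-\frac12\|\partial_bg\|^2
=\frac12\tr\partial_b^2g+|z|^2Q(b),
$$
where $Q(b):=(\tr A_b)^2-2\|A_b\|^2$.

We sum over a real euclidean orthonormal basis of $\C^n$ adapted to the splitting $\C z\oplus(\C z)^\perp$. Its first two vectors are $u\nu$ and $uJ\nu$, and the others have $g$-length $\sqrt u$. If $e$ runs over a real $g$-orthonormal basis of $\C^n$, we obtain
\begin{equation}\label{eq:sum}
\frac{\Delta F}F=\frac12\tr\Delta g+\sigma\sum_eQ(e)+\sigma^2\big(Q(\nu)+Q(J\nu)\big).
\end{equation}
Since $\tr|\gamma|^2=|z|^2\ell$, formula (\ref{eq:Delta g}) gives
\begin{equation}\label{eq:term 1}
\frac12\tr\Delta g=2(n-1)(mu+\sigma\ell)+4mu^2+8u\sigma\ell .
\end{equation}

To evaluate the other terms, write $A_b=\beta g+B_b$, where
$$
\beta:=g(b,\nu),\qquad B_b(X,X):=g(X,\xi)g(X,Pb)+g(X,\eta)g(X,PJb).
$$
Then
\begin{align*}
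Q(b)&=(\tr B_b)^2-2\|B_b\|^2+(2m-4)\beta\tr B_b+m(m-2)\beta^2,\\
\tr B_b&=g(\xi-J\eta,b),\\
2\|B_b\|^2&=p\,g(Pb,Pb)+g(\xi,b)^2+(1-q)\,g(PJb,PJb)+g(\eta,Jb)^2\\
&\qquad+2a\,g(Pb,PJb)+2g(\xi,Jb)\,g(\eta,b).
\end{align*}
The endomorphism $PJ$ has trace zero. Hence the sums over $b=e$ of
$$
(\tr B_b)^2,\qquad 2\|B_b\|^2,\qquad \beta\tr B_b,\qquad \beta^2
$$
are respectively $\ell+2w$, $(m+1)\ell-2w$, $\ell$ and $1$. Thus
\begin{equation}\label{eq:term 2}
\sum_eQ(e)=4w+(m-4)\ell+m(m-2).
\end{equation}

For $b=J\nu$ both $\beta$ and $B_b$ vanish, so $Q(J\nu)=0$. For $b=\nu$ we have $\beta=1$, $\tr B_\nu=\ell$ and $\|B_\nu\|^2=p^2+(1-q)^2+2a^2$. Therefore
\begin{equation}\label{eq:term 3}
Q(\nu)=-(1-p-q)^2-4a^2+(2m-4)\ell+m(m-2).
\end{equation}

On the other hand, by Lemma \ref{lm:div},
$$
\dv_EY=\big(2(n-1)+(m+3)u-m+1\big)(mu+\sigma\ell)+2(m+3)u\sigma p .
$$
Substitute (\ref{eq:term 1})--(\ref{eq:term 3}) into (\ref{eq:sum}) and subtract. The terms containing $n$ cancel. Using $\sigma=u-1$ we are left with
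\begin{align*}
\frac{\Delta F}F-\dv_EY=\sigma\Big[&4w-mu+\big((m+1)u-1\big)\ell-2(m+3)up\\
&-\sigma(1-p-q)^2-4\sigma a^2\Big].
\end{align*}
Inserting $\ell=1+p-q$ turns the bracket into $-G$. This proves (\ref{eq:identity}).

It remains to estimate $w$. If $m=1$ then $\xi$ and $\eta$ are parallel, so $w=0$ and $G\ge7p+q$. If $m\ge3$ we use the fact that $J\nu-\eta$ has $g$-length $\sqrt q$, which gives
$$
w=g(J\xi,J\nu)-g(J\xi,J\nu-\eta)\le p+\sqrt{pq}.
$$
Since $u\ge1$, it follows that
$$
G\ge5p+3q-4\sqrt{pq}=p+2q+\big(2\sqrt p-\sqrt q\big)^2\ge p+q . \qedhere
$$
\end{proof}

\subsection{Proof of the theorem}

\begin{proposition}\label{prop:symmetry}
Every isoperimetric cycle becomes circular after a suitable holomorphic isometry.
\end{proposition}

\begin{proof}
Let $S$ be isoperimetric, and position it as in Lemma \ref{lm:center}. The flow of a constant field $b$ carries $S$ to its euclidean translate $S+\varepsilon b$, which lies in the ball for small $\varepsilon$. The second assertion of Lemma \ref{lm:multiplier} applies to each such flow.

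Translations do not change tangent planes. So if we sum over a real euclidean orthonormal basis of vectors $b$, we obtain
$$
0\le\int\frac{\Delta F}F\,d\|S\|-H\,S(\Delta\lambda).
$$
By Lemma \ref{lm:volume} and the first assertion of Lemma \ref{lm:multiplier},
$$
H\,S(\Delta\lambda)=H\,\delta\V(Y)=\delta\M(Y)=\int\dv_EY\,d\|S\| .
$$
The origin has $\|S\|$-measure zero, so Prop. \ref{prop:laplacian} now yields
$$
0\le-\int\sigma G\,d\|S\|\le-\int\sigma(p+q)\,d\|S\| .
$$
Since $\sigma>0$ away from the origin, $p=q=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $v_0>0$, and let $S_0$ be the minimizer of $\mathcal F$ given by Lemma \ref{lm:existence}. If $\V(S_0)=0$ then $\mathcal F(S_0)=\M(S_0)\ge0$. Otherwise $S_0$ is isoperimetric. In that case Props. \ref{prop:symmetry} and \ref{prop:circular}, together with (\ref{eq:Psi}), give
$$
\M(S_0)\ge I(|\V(S_0)|)\ge\Psi(\V(S_0)).
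$$
In both cases $\mathcal F\ge0$ on all cycles. For cycles with $|\V(S)|=v_0$ this is (\ref{eq:main}). Since $v_0$ was arbitrary and the case $\V(S)=0$ is trivial, the inequality is proved.

A nonzero cycle that gives equality in (\ref{eq:main}) is therefore isoperimetric. By Props. \ref{prop:symmetry} and \ref{prop:circular} it is a standard sphere. Conversely, standard spheres give equality by the computation following the definition of $I$.
\end{proof}

\subsection{Complex submanifolds}

Let $T$ be the current of integration over a relatively compact domain in a $k$-dimensional complex subvariety, possibly singular. Then $T(\omega^k/k!)=\M(T)$. Thus $\M(\partial T)\ge I(\M(T))$ whenever the boundary has finite mass. For immersed manifolds the conclusion takes the following form.

\begin{corollary}\label{cor:submanifolds}
Let $f:X\to\CH^n$ be a holomorphic immersion of a complex manifold of dimension $k$, and give $X$ the induced metric. Let $\Omega\subset X$ be a nonempty relatively compact open set with smooth boundary, and let $\Omega^*\subset\CH^k$ be a geodesic ball of the same volume.
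\begin{itemize}
\item $\vol(\partial\Omega)\ge\vol(\partial\Omega^*)$, with equality only if $f(\Omega)$ is a geodesic ball in a totally geodesic $\CH^k$.
\item The first Dirichlet eigenvalue of $\Omega$ is at least that of $\Omega^*$.
\item Every $\varphi\in C_c^\infty(X)$ satisfies
$$
\Big(\int_X|\nabla\varphi|\Big)^2\ge4k^2\Big(c_k^{1/k}\,\|\varphi\|_{2k/(2k-1)}^2+\|\varphi\|_1^2\Big).
$$
\end{itemize}
\end{corollary}

\begin{proof}
The cycle $S:=f_\#[\partial\Omega]$ has $\V(S)=\vol(\Omega)$ and $\M(S)\le\vol(\partial\Omega)$. So Thm. \ref{thm:main} gives the first inequality.

In the case of equality $S$ is a standard sphere. No mass is lost under $f_\#$, so $f(\partial\Omega)$ lies in this sphere, which we may take to be centered at the origin. The maximum principle, applied to linear functions and to $|z|^2$, shows that $f$ maps $\Omega$ into the open ball of $\CH^k$ bounded by $S$. This map is open and proper, hence surjective.

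The second assertion follows from the first by the usual rearrangement of an eigenfunction onto concentric balls of $\CH^k$ (\cite{Chavel}, Chapter IV).

For the third, put $v(\tau):=\vol\{|\varphi|>\tau\}$. The coarea formula, the first assertion, and the triangle inequality in $\R^2$ give
$$
\int_X|\nabla\varphi|\ge\int_0^\infty I(v(\tau))\,d\tau
\ge2k\left[c_k^{1/k}\Big(\int_0^\infty v^{1-1/2k}\,d\tau\Big)^2+\Big(\int_0^\infty v\,d\tau\Big)^2\right]^{1/2}.
$$
The last integral is $\|\varphi\|_1$. The one before it is at least $\|\varphi\|_{2k/(2k-1)}$, by Minkowski's inequality.
\end{proof}

\section{Open questions}

{\bf 1.} We have not solved the corresponding problem in $\C\mathbb P^n$, where the symplectic volume is defined only modulo $c_k$. In codimension one the minimizers are conjectured to be tubes about linear subspaces (see \cite{Viana} for the history), so the answer should involve more than spheres. Does a $(2k-1)$-cycle of least mass with given symplectic volume always lie in a linear $\C\mathbb P^k$?

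{\bf 2.} Thm. \ref{thm:main} bounds the symplectic volume of a filling, whereas Almgren's theorem bounds its mass. What is the sharp bound for the least mass of a filling in $\CH^n$? The question seems hardest for fillings of dimension strictly between $n$ and $2n$, where there are no totally real subspaces to serve as models.

{\bf 3.} The powers of the invariant $4$-form of quaternionic hyperbolic space calibrate the quaternionic subspaces, so the statement of Thm. \ref{thm:main} has an obvious analogue there. Is it true? Our argument depends on the identity $\Delta\lambda=\Lie_Y\lambda$, for which we know no quaternionic substitute.

\end{document}
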